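\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\CS}{\operatorname{CS}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\eop}{\hspace*{\fill}$\square$}
\newcommand{\sect}[1]{\vspace{0.1in}\par{\bf #1}\par}
\begin{document}

\title{{\large\bf GLOBAL RIGIDITY OF HYPERBOLIC}\\{\large\bf CONE STRUCTURES}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\bf Introduction.} A hyperbolic cone structure on a closed 3-manifold is a hyperbolic metric which is singular along a link, with one cone angle for each component. The basic question about the moduli space of these structures is whether Mostow's theorem extends to it: do the cone angles determine the structure?

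Zhou [{\bf Z}] proved that they do when all angles are less than $2\pi/3$. Kojima [{\bf K}] proved it for angles at most $\pi$, and Weiss [{\bf We2}] allowed vertices under the same bound. For angles at most $2\pi$, Hodgson and Kerckhoff [{\bf HK}] proved local rigidity. Above $2\pi$ global rigidity can fail [{\bf I}]. The global theorems are proved by decreasing the angles until Mostow's theorem applies. Beyond $\pi$ the singular locus may run into itself during such a deformation [{\bf Y1}], and global rigidity between $\pi$ and $2\pi$ has remained open. (The corresponding problem for convex polyhedra was recently settled in [{\bf LX}].) We prove it in the whole range.

{\sc Theorem A.} {\em Let $\Sigma$ be a link with $m$ components in a closed orientable 3-manifold $X$. Two hyperbolic cone structures on $(X,\Sigma)$ with the same cone angles, all in $(0,2\pi]$, are isometric by a homeomorphism of $(X,\Sigma)$ isotopic to the identity. The cone angles identify the moduli space of marked structures with angles at most $2\pi$ with an open subset of $(0,2\pi]^m$.}

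The proof does not deform the cone structures. It comes from a sharp volume inequality for smooth metrics. Let $g_1$ have sectional curvature at least $-1$. Let $K_1,K_2,K_3$ be the eigenvalues of its curvature operator, and $\sigma_1,\sigma_2,\sigma_3$ corresponding orthonormal 2-forms. For another metric $g$ put
$$w(g)=\sum_l(1+K_l)\,|\sigma_l|_g ,$$
taking the least value where the $\sigma_l$ are not unique. We write $R$ for scalar curvature.

{\sc Theorem B.} {\em Let $g_0,g_1$ be smooth metrics on a closed orientable 3-manifold, and let $g_1$ have sectional curvature at least $-1$. Then}
$$\vol(g_1)\leqslant\int\Big(\frac{2w(g_0)-R(g_0)}{6}\Big)_+^{3/2}dV_{g_0}.$$

Equality holds for $g_0=g_1$. When $g_1$ is hyperbolic, $w=0$, and we recover without Ricci flow a known consequence of Perelman's work (see [{\bf AST}]). At the opposite end, the method shows that nonnegatively curved 3-manifolds are area-extremal in the sense of Gromov [{\bf G}].

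{\sc Theorem C.} {\em Let $g_1$ have nonnegative sectional curvature on a closed orientable 3-manifold. If $g_0\geqslant g_1$ on 2-vectors and $R(g_0)\geqslant R(g_1)$, then $R(g_0)=R(g_1)$.}

Statements of this kind go back to Llarull [{\bf Ll}], Goette and Semmelmann [{\bf GS}] and Listing [{\bf Li}]. For a general metric with nonnegative curvature operator, the index argument needs a nonzero Euler characteristic. See [{\bf FSS}] for what is known in odd dimensions.

Here is the idea. A connection $A$ and a spinor $\psi$ define a complex connection $A+i\varphi$, where $\varphi$ is the conformal frame of $\psi$. The pairs for which $\psi$ is harmonic form a middle-dimensional cycle in the space of complex connections, and its homology class does not depend on the metric. The Lichnerowicz formula bounds the real part of a holomorphic Chern--Simons function $F$ on this cycle. On the cycle of $g_1$ the maximum is $2\vol(g_1)$, and it is attained at a critical point of $F$. Hence the integral of $e^{kF}$ grows like $e^{2k\vol(g_1)}$, and by Stokes' theorem the cycle of $g_0$ must rise at least as high.

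Integration cycles for the complex Chern--Simons function come from Witten [{\bf Wi2}]. The use of harmonic spinors and their frames comes from [{\bf Wi1}] and [{\bf N}]. All the integrals in this paper are finite-dimensional.

There are six sections. \S1 lists the results which we quote. \S2 introduces the cycle and states a comparison theorem. We make the relevant part of the cycle compact in \S3 and prove the comparison theorem in \S4. In \S5 we show that the cone angles determine the holonomy. Theorems A, B and C are deduced in \S6.

\sect{\S1 Preliminaries}

Throughout, $X$ is closed, connected and oriented. Two cone structures on $(X,\Sigma)$ define the same marked structure if they are isometric by a homeomorphism of the pair isotopic to the identity.

{\sc Theorem 1.1.} ([{\bf HK}]) {\em The cone angles define a local homeomorphism from the space of marked hyperbolic cone structures on $(X,\Sigma)$ with angles in $(0,2\pi]$ to $(0,2\pi]^m$.}

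{\sc Theorem 1.2.} (Yoshida [{\bf Y2}]) {\em Suppose that two hyperbolic cone structures on $(X,\Sigma)$ have the same cone angles and conjugate holonomy representations $\pi_1(X-\Sigma)\to PSL_2(\mathbb C)$. Then they define the same marked structure.}

The holonomy of a hyperbolic cone structure is irreducible [Lemma 6.35, {\bf We1}]. Irreducible representations in $SL_2(\mathbb C)$ with the same character are conjugate [{\bf CS}].

Given a smooth metric on $X$, we write $|\cdot|_p$ for the $L^p$ norm. We put $\Lambda=(1+\Delta)^{1/2}$ and write $\|x\|_s=|\Lambda^sx|_2$ for the norm of $H^s$. Forms are expanded in a global orthonormal coframe and treated as vector-valued functions. By frequencies we mean eigenvalues of $\Lambda$.

We use the embeddings $H^{1/2}\subset L^3$ and $H^1\subset L^6$, and the continuity of multiplication
$$H^{s_1}\times H^{s_2}\to H^{s_1+s_2-3/2}\qquad(s_1,s_2<3/2,\ \ s_1+s_2>0).\eqno(1.1)$$
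Since $\Lambda$ is bounded from $W^{1,3/2}$ to $L^{3/2}$, we also have
$$\|x\|_{1/2}^2=\langle\Lambda x,x\rangle\leqslant C|x|_3\,(|x|_{3/2}+|dx|_{3/2}).\eqno(1.2)$$

\sect{\S2 Harmonic Spinors and the Chern--Simons Function}

Identify $\mathbb R^3$ with the imaginary quaternions, with basis $\mathbf q_1,\mathbf q_2,\mathbf q_3$. The complex unit $i$ commutes with all quaternions. For forms with values in $\mathbb R^3$ or $\mathbb C^3$, the dot and cross products are combined with the wedge product. A connection is such a 1-form $\cA$. Its curvature is $F_\cA=d\cA+\frac12\cA\times\cA$, and
$$\CS(\cA)=\int_X\tfrac12\cA\cdot d\cA+\tfrac16\cA\cdot(\cA\times\cA).$$
This is a continuous cubic polynomial on $H^{1/2}$, with differential $a\mapsto\int a\cdot F_\cA$. For real $A$ and $\varphi$,
$$\im\CS(A+i\varphi)=\int\varphi\cdot F_A-\varphi^1\wedge\varphi^2\wedge\varphi^3 .\eqno(2.1)$$

Let $g_t$, $0\leqslant t\leqslant1$, be a smooth path of smooth metrics. Choose a smooth path of oriented orthonormal coframes $e_t$. The Levi-Civita connection $\omega_t$ is defined by $de_t+\omega_t\times e_t=0$, and $e_t\cdot F_{\omega_t}=-\frac12R_t\,dV_t$.

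A spinor is a quaternion-valued function $\psi$. For a real connection $A$, put
$$\nabla\psi=d\psi+\tfrac12A\psi-\tfrac12\psi\omega_t,\qquad D_{t,A}\psi=\sum_l(\nabla_l\psi)\,\mathbf q_l,\qquad\varphi=\psi e_t\bar\psi,\qquad u=|\psi|^2 .$$
Here $\nabla_l$ is the derivative along the $l$-th vector of the frame dual to $e_t$. The operator $D_{t,A}$ is the real form of the Dirac operator twisted by $A$, so it is elliptic and self-adjoint. At each point $\varphi=uQe_t$ with $Q\in SO(3)$.

{\sc Lemma 2.1.} {\em For all $A$ and $\psi$,}
$$\im\CS(A+i\varphi)=\int\big(2|D_{t,A}\psi|^2-2|\nabla\psi|^2-\tfrac12R_tu-u^3\big)\,dV_t .$$

{\sc Proof.} The curvature of $\nabla$ is $\psi\mapsto\frac12(F_A\psi-\psi F_{\omega_t})$. Let a subscript $l$ denote the coefficient of $*e_t^l$ in a 2-form. Then
$$D_{t,A}^2\psi=\nabla^*\nabla\psi-\tfrac12\sum_l(F_{A,l}\psi-\psi F_{\omega_t,l})\,\mathbf q_l .$$
The inner product of the last term, with its sign, and $\psi$ is $\frac12\varphi\cdot F_A/dV_t+\frac14R_tu$. Integrate and use (2.1).\eop

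Until the end of \S4, we fix $0<\tau\leqslant1/3$ and assume that $g_1$ has sectional curvature at least $-1+4\tau$. We put $V=\vol(g_1)$ and define $\Lambda$ and the norms by $g_1$ and $e_1$. Let
$$\cA_1=\omega_1+ie_1,\qquad T=-F_{\cA_1}=\tfrac12e_1\times e_1-F_{\omega_1}.$$
The form $T$ is real and equals $S(*e_1)$, where $S$ is a symmetric matrix with eigenvalues $1+K_l$. Thus $T=\sum(1+K_l)\sigma_l\,n_l$ with unit vectors $n_l\in\mathbb R^3$, and $\varphi\cdot T\leqslant w(g_t)\,u\,dV_t$.

Write $\cA=\cA_1+a$ and $a=\alpha+i\beta$. Let $q_s$ be the complex quadratic form which extends $\|\cdot\|_s^2$, so that $\re q_s(a)=\|\alpha\|_s^2-\|\beta\|_s^2$. Define
$$F(a)=-i\Big(\CS(\cA)+\int\cA\cdot T\Big),\qquad f_0=F-\tau q_0 .$$
Both polynomials have a critical point at $a=0$.

Let $Z$ be the set of triples $z=(t,A,\psi)$, with $A$ and $\psi$ smooth, such that $D_{t,A}\psi=0$. To $z$ we associate the connection $A+i\varphi$. So $a(z)$ is given by $\alpha=A-\omega_1$ and $\beta=\varphi-e_1$. By Lemma 2.1, on $Z$ we have
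$$\re F\leqslant\int\big((w(g_t)-\tfrac12R_t)\,u-u^3-2|\nabla\psi|^2\big)\,dV_t .\eqno(2.2)$$
Put
$$h_0(z)=\re f_0(a(z)),\qquad Z_0=\{z\in Z\mid h_0(z)\geqslant0\}.$$
Since $|\beta|_2^2\leqslant C(1+\int u^2)$, it follows from (2.2) that $h_0$, $|\psi|_6$, $|\nabla\psi|_2$ and $|\alpha|_2$ are bounded on $Z_0$.

{\sc Lemma 2.2.} {\em We have $h_0=2V$ at the points $p_\pm=(1,\omega_1,\pm1)$. At every point of $Z$ with $t=1$,}
$$2V-h_0\geqslant2|\nabla\psi|_2^2+\int u(u-1)^2+\tau\big(|\alpha|_2^2+|\beta|_2^2\big).$$

{\sc Proof.} We have $\varphi\cdot T=u\tr(Q^{T}S)\,dV_1$ and $\tr S=3+\frac12R_1$. So Lemma 2.1 gives
$$2V-\re F=\int2|\nabla\psi|^2+(u-1)^2(u+2)+u\tr\big((1-Q)^{T}S\big).$$
The last term is at least $4\tau u(3-\tr Q)$, while $|\beta|^2=3(u-1)^2+2u(3-\tr Q)$. Hence the integrand is at least $2|\nabla\psi|^2+u(u-1)^2+2\tau|\beta|^2$. Now add $\tau\re q_0$.\eop

The next theorem compares the two ends of $Z$. The volume inequality needs only $O=0$. A nonzero $O$ will be used to detect the holonomy.

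{\sc Theorem 2.3.} {\em Let $O$ be an entire function of $a\in L^2$ which is Lipschitz on bounded sets. Suppose that $|O(a(z))|\leqslant V/4$ on $Z_0$. For $j=0,1$ and $|\zeta|=1$, put
$$\mu_j(\zeta)=\sup\{h_0(z)+\re\zeta O(a(z))\mid z\in Z_0,\ t=j\},$$
with $\sup\varnothing=-\infty$, and let $\mu=\max(V,\min(\mu_0,\mu_1))$. Then the mean of $\mu$ over the unit circle is at least $2V$.}

\sect{\S3 Compactness}

We need to make $\re f_0$ negative where $\|\alpha\|_1$ is large, without raising it much anywhere. Subtracting a small multiple of $q_1$ is not enough, because $\|\beta\|_1$ may exceed $\|\alpha\|_1$ when $\psi$ concentrates. We therefore first penalize concentration, using the Chern--Simons function of the high frequencies.

For $t=1$, write $\psi=\pm1+\chi$, with the sign which makes $\|\chi\|_1$ least.

{\sc Proposition 3.1.} {\em Let $0<\eta<1$. There are continuous polynomials $f_1,f_2,f_3$ of $a\in H^1$, each with value $f_0(0)$ and zero differential at $a=0$, with the following properties. Put $h_j(z)=\re f_j(a(z))$ and $Z_j=\{z\in Z_{j-1}\mid h_j(z)\geqslant0\}$. Then

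1) $h_j\leqslant h_{j-1}+\eta$ on $Z_{j-1}$;

2) $\|\alpha\|_1$ is bounded on $Z_3$;

3) for some $c>0$, we have $2V-h_3\geqslant c(\|\alpha\|_1^2+\|\chi\|_1^2)$ on $Z_3\cap\{t=1\}$.}

{\sc Proof.} Step 1). Let $f_1=f_0-\varepsilon_1q_{1/2}$. On $Z_0$, the definition of $\nabla$ gives $|d\psi|_2\leqslant C(1+|\alpha|_3)$. The same bound then holds for $|d\beta|_{3/2}$, where $d$ is applied to the components. By (1.2),
$$\|\beta\|_{1/2}^2\leqslant C|\beta|_3\,(1+\|\alpha\|_{1/2}).\eqno(3.1)$$
As $|\beta|_3$ is bounded, $h_1\leqslant h_0+C\varepsilon_1-\frac12\varepsilon_1\|\alpha\|_{1/2}^2$. This gives 1) for $j=1$ when $\varepsilon_1$ is small. It also shows that $\|\alpha\|_{1/2}$, $\|\beta\|_{1/2}$ and $\|\psi\|_1$ are bounded on $Z_1$.

Now let $t=1$ and $G=2V-h_0$. We claim that on $Z_0$
$$\|\beta\|_{1/2}^2\leqslant\tfrac12\|\alpha\|_{1/2}^2+CG .\eqno(3.2)$$
Let $\nabla^0$ be the connection on spinors given by $A=\omega_1$. It annihilates $\pm1$, and the scalar part of $\nabla^0\psi$ is the differential of the scalar part of $\psi$. The formula for $|\beta|^2$ in Lemma 2.2 shows that $\operatorname{dist}(\psi,\{\pm1\})\leqslant C|\beta|$ at each point. So the Poincar\'e inequality for the scalar part gives
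$$\|\chi\|_1\leqslant C(|\nabla^0\psi|_2+|\beta|_2)\leqslant C(|\nabla\psi|_2+|\alpha|_2+|\beta|_2)+C|\alpha|_3|\chi|_6 .$$

If $\|\alpha\|_{1/2}$ is below a small constant $c_1$, the last term is absorbed, and $\|\chi\|_1^2\leqslant CG$ by Lemma 2.2. We have $G\leqslant2V$ and
$$\beta=\pm(\chi e_1+e_1\bar\chi)+\chi e_1\bar\chi,\eqno(3.3)$$
so (1.1) gives $\|\beta\|_{1/2}^2\leqslant CG$.

If $\|\alpha\|_{1/2}\geqslant c_1$, we use the pointwise bound $|\beta|^3\leqslant C(|\beta|^2+u(u-1)^2)$. Then (3.1) gives $\|\beta\|_{1/2}^2\leqslant CG^{1/3}\|\alpha\|_{1/2}^{4/3}$, and (3.2) follows from Young's inequality.

For small $\varepsilon_1$, (3.2) gives $2V-h_1\geqslant\frac12G+\frac12\varepsilon_1\|\alpha\|_{1/2}^2$. Fix such an $\varepsilon_1$, and put $\varrho=\|\alpha\|_{1/2}+\|\chi\|_1$. The same two cases, together with the bound for $\|\psi\|_1$ on $Z_1$, give a $c_2>0$ such that
$$2V-h_1\geqslant c_2\varrho^2\quad\mbox{on }Z_1\cap\{t=1\}.\eqno(3.4)$$

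Step 2). We need the following splitting lemma, of the kind used in concentration-compactness. Choose $c_0>0$ such that $dV_t\geqslant c_0\,dV_1$ for all $t$.

{\sc Lemma 3.2.} {\em For each $\eta'>0$, the following holds for all small $\delta>0$. Let $z\in Z_1$ and $\lambda\geqslant1/\delta$. Suppose that the parts of $\alpha$ and $\psi$ with frequencies in $[\delta\lambda,\lambda/\delta]$ have norms less than $\delta$ in $H^{1/2}$ and $H^1$ respectively. If $P$ is the projection onto the frequencies above $\lambda$, then}
$$\im\CS(Pa)\leqslant\eta'-c_0|P\psi|_6^6 .$$

{\sc Proof of the lemma.} Take a sequence of counterexamples with $\delta\to0$, so that $\lambda\to\infty$. Call a bounded sequence $x$ in $H^s$ {\em low} if, up to a sequence tending to zero in $H^s$, it satisfies $\|x\|_{s+1/4}=o(\lambda^{1/4})$. Call it {\em high} if, in the same sense, $\|x\|_{s-1/4}=o(\lambda^{-1/4})$. We have $Px\to0$ for a low sequence and $x-Px\to0$ for a high one. So a sequence which is both low and high tends to zero.

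Both properties are preserved by multiplication by smooth functions, and by the operators $D_{t,0}:H^1\to L^2$, uniformly in $t$. Consider the products $H^{1/2}\times H^1\to L^2$ and $H^1\times H^1\to H^{1/2}$ of bounded sequences. By (1.1), a product with a low factor is low, and a product with a high factor is high.

By hypothesis, $P\alpha$ and $P\psi$ are high, while $\alpha-P\alpha$ and $\psi-P\psi$ are low. The fixed forms $\omega_1$ and $e_1$ are low. Therefore $D_{t,P\alpha}P\psi$ is high, and it differs from $D_{t,A}\psi=0$ by a low sequence. So it tends to zero in $L^2$.

In the same way $\varphi'=(P\psi)e_t\overline{P\psi}$ is high and $\beta-\varphi'$ is low. So $P\beta-\varphi'\to0$ in $H^{1/2}$, and
$$\CS(Pa)-\CS(P\alpha+i\varphi')\to0 .$$
Apply Lemma 2.1 to the connection $P\alpha$ and the spinor $P\psi$. Since $P\psi\to0$ in $L^2$, we get $\im\CS(Pa)\leqslant o(1)-c_0|P\psi|_6^6$, a contradiction.\eop

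We return to the proposition. Let $M$ be a large number, which will be specified in Step 3 in terms of $Z_0$ alone. Let $P_j$ be the projection onto the frequencies above $\delta^{-3j}$, and put
$$f_2(a)=f_1(a)-\frac{iM}{J}\sum_{j=1}^J\CS(P_ja).$$
The bands $[\delta^{1-3j},\delta^{-1-3j}]$ are disjoint. So at each point of $Z_1$, the hypothesis of Lemma 3.2 fails for at most $C/\delta^2$ values of $j$. For those values $\im\CS(P_ja)+c_0|P_j\psi|_6^6$ is still bounded, independently of $\delta$ and $j$. Hence for any $\eta_1\in(0,\eta]$, any small $\delta$, and $J$ large in terms of $\delta$,
$$h_2\leqslant h_1+\eta_1-c_0M\min_j|P_j\psi|_6^6\quad\mbox{on }Z_1.\eqno(3.5)$$
This gives 1) for $j=2$.

If $t=1$ and $\varrho\leqslant1$, then (3.3) gives $\|P_j\beta\|_{1/2}\leqslant C(\delta\varrho+\varrho^2)$. So by (2.1),
$$|h_2-h_1|\leqslant CM(\delta+\varrho)\varrho^2 .$$
Choose $\varrho_0\leqslant1$ with $2CM\varrho_0\leqslant c_2/2$. Then choose $\eta_1\leqslant c_2\varrho_0^2/2$, then $\delta\leqslant\varrho_0$, and finally $J$. Use the last estimate when $\varrho\leqslant\varrho_0$, and (3.5) when $\varrho\geqslant\varrho_0$. With (3.4) we get
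$$2V-h_2\geqslant\tfrac12c_2\varrho^2\quad\mbox{on }Z_1\cap\{t=1\}.\eqno(3.6)$$

Step 3). On $Z_0$, the $L^3$ elliptic estimate for $D_{t,0}$ gives
$$|d\psi|_3\leqslant C(1+|\alpha|_6)|\psi|_6\leqslant C(1+\|\alpha\|_1).\eqno(3.7)$$
At a point of $Z_2$, (3.5) provides a $j\leqslant J$ with $|P_j\psi|_6^6\leqslant(\sup h_0+2)/c_0M$. The remainder $\psi-P_j\psi$ is bounded in $L^\infty$, because it is bounded in $L^2$ and lies in a fixed finite-dimensional space. Thus
$$\|\beta\|_1\leqslant C\big(1+|\psi-P_j\psi|_\infty|d\psi|_2+|P_j\psi|_6|d\psi|_3\big)\leqslant C'+C_1M^{-1/6}\|\alpha\|_1 .$$
Here $C'$ depends on all the earlier choices, but $C_1$ depends only on $Z_0$. We take $M=(2C_1)^6$. Then on $Z_2$
$$\|\beta\|_1^2\leqslant\tfrac12\|\alpha\|_1^2+2C'^2 .\eqno(3.8)$$
Let $f_3=f_2-\varepsilon_3q_1$. For small $\varepsilon_3$, (3.8) gives 1) for $j=3$, and also 2).

For $t=1$, (3.3) and (3.7) give $\|\beta\|_1\leqslant C\varrho(1+\|\alpha\|_1)$. Using this for small $\varrho$, and (3.8) otherwise, we get $\|\beta\|_1^2\leqslant\frac12\|\alpha\|_1^2+C\varrho^2$ on $Z_2$. With (3.6), this gives 3) for small $\varepsilon_3$.\eop

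\sect{\S4 The Integral over Harmonic Spinors}

In this section we prove Theorem 2.3. Fix $0<\eta<\min(1,V/20)$ and apply Proposition 3.1.

{\em Reduction to finitely many variables.} On $Z_3$ the connection $A$ is bounded in $H^1$. Starting from (3.7), the Dirac equation bounds $\psi$ in $W^{1,4}\subset L^\infty$, and then in $H^2$. So $\beta$ is bounded in $H^2$. For $t=1$ we have $D_{1,\omega_1}\chi=-\frac12\sum\alpha_l\psi\mathbf q_l$, and therefore
$$\|\beta\|_2\leqslant C\|\chi\|_2\leqslant C(\|\alpha\|_1+\|\chi\|_1).$$

Let $W$ be the space of $\mathbb R^3$-valued 1-forms with frequencies at most $\lambda$. Let $N$ be its dimension and $\Pi$ the projection onto it. For $\alpha\in W$ put
$$\Phi(z)=\alpha+i\Pi\beta\in W\otimes\mathbb C .$$
The set $K=\{z\in Z_3\mid\alpha\in W\}$ is compact. Since $df_3(0)=0$, on $K$ we have
$$|f_3(\Phi(z))-f_3(a(z))|\leqslant C\|a\|_1\|\beta\|_2/\lambda,$$
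with $C$ independent of $\lambda$. So we can take $\lambda$ so large that replacing $a(z)$ by $\Phi(z)$ changes $f_3$ and $O$ by less than $\eta$ on $K$, and
$$2V-\re f_3\circ\Phi\geqslant\tfrac12c\,(\|\alpha\|_1^2+\|\chi\|_1^2)\quad\mbox{on }K\cap\{t=1\}.\eqno(4.1)$$

The linearization of the Dirac equation at $p_\pm$, with $t$ fixed, is
$$(\alpha,\chi)\mapsto D_{1,\omega_1}\chi\pm\tfrac12\sum\alpha_l\mathbf q_l .$$
The first term has finite-dimensional cokernel, and the second is pointwise onto. So we may also assume that this map is onto for $\alpha\in W$.

Choose an open ball $W_0\subset W$ which contains all the $\alpha$ occurring in $K$. By compactness, there is a finite-dimensional space $Y$ of smooth spinors with $Y+\operatorname{image}D_{t,A}=L^2$ for all $(t,\alpha)\in[0,1]\times W_0$. The index is zero, so the spaces $D_{t,A}^{-1}(Y)$ form a smooth vector bundle $E$ of rank $\dim Y$ over $[0,1]\times W_0$. The base is contractible, so we can orient $E$. The Dirac operator is a smooth map $D:E\to Y$, and its zero set is the part of $Z$ with $\alpha\in W_0$. The map $\Phi$ and the functions $h_j$ are defined on all of $E$ by the same formulas.

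{\em The cycle.} Let $K'=\{z\in K\mid\re f_3(\Phi(z))\geqslant V/2\}$. By 1) of Proposition 3.1, all the $h_j$ are positive on $K'$. So $K$ is a neighborhood of $K'$ in $D^{-1}(0)$. Choose a smooth compactly supported function $\xi$ on $E$ which equals 1 near $K'$, with $\supp\xi\cap D^{-1}(0)\subset K$. Then $\re f_3\circ\Phi<V/2$ on $\supp d\xi\cap D^{-1}(0)$.

Near $p_\pm$, the map $D$ and its restriction to $t=1$ are submersions. Perturb $D$ slightly, outside a neighborhood of these two points, so that 0 becomes a regular value on $E$ and on $\partial E$. The new zero set $L$ is an oriented $(N+1)$-manifold. Its boundary is $L_1-L_0$, where $L_j$ lies over $t=j$. By compactness, for a small enough perturbation and all $|\zeta|=1$, we have
$$\re(f_3+\zeta O)\circ\Phi\leqslant\begin{cases}\mu_j(\zeta)+6\eta&\mbox{on }L_j\cap\supp\xi,\\ V&\mbox{on }L\cap\supp d\xi.\end{cases}\eqno(4.2)$$
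By (4.1), we may also assume that $\re f_3\circ\Phi<2V$ on $L_1\cap\supp\xi$, except at $p_\pm$.

{\em The upper bound.} Let $\Omega$ be a nonzero constant holomorphic $N$-form on $W\otimes\mathbb C$. For $k>0$ put
$$I(k,\zeta)=\int_{L_1}\xi\,\Phi^*\big(e^{k(f_3+\zeta O)}\Omega\big).$$
The form in parentheses is holomorphic of top degree, hence closed. By Stokes' theorem, $I(k,\zeta)$ equals the same integral over $L_0$, plus an integral over $L$ with $d\xi$ in place of $\xi$. Applying (4.2) to both expressions gives
$$|I(k,\zeta)|\leqslant Ce^{k(\mu(\zeta)+6\eta)}\qquad(|\zeta|=1).\eqno(4.3)$$

{\em The lower bound.} The function $f_3\circ\Phi$ on $L_1$ is critical at $p_\pm$, since $\Phi(p_\pm)=0$ and $df_3(0)=0$. Its Hessian there is $v\mapsto f_3''(0)(d\Phi\,v,d\Phi\,v)$. By (4.1), the real part of this Hessian is negative definite. So $d\Phi$ is injective on the tangent space of $L_1$. Its image contains no complex line, because a complex quadratic form changes sign under multiplication by $i$. Hence $\Phi^*\Omega\neq0$ on this tangent space.

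By Laplace's method, each of the points $p_\pm$ contributes
$$k^{-N/2}e^{kf_3(0)}(c_\pm+o(1))$$
to $I(k,0)$, with $c_\pm\neq0$. The rest of $L_1$ contributes exponentially less.

The involution $\psi\mapsto-\psi$ exchanges $p_\pm$ and preserves $\Phi$. It acts by $-1$ on the fibers of $E$ and on $Y$. These have the same dimension, so the involution preserves the orientation of the zero set near $p_\pm$. Therefore $c_+=c_-$, and
$$\lim_{k\to\infty}k^{-1}\log|I(k,0)|=2V .$$

Finally, $I(k,\zeta)$ is entire in $\zeta$. So $\log|I(k,0)|$ is at most the mean of $\log|I(k,\zeta)|$ over the unit circle. By (4.3), $2V$ is at most the mean of $\mu$ plus $6\eta$. The function $\mu$ does not depend on $\eta$, so Theorem 2.3 follows.\eop

{\sc Corollary 4.1.} {\em If $g_1$ has sectional curvature greater than $-1$, then for every $g_0$}
$$2\vol(g_1)\leqslant\sup_{v\in H^1}\int\big((w(g_0)-\tfrac12R_0)v^2-v^6-2|dv|^2\big)\,dV_0 .$$

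{\sc Proof.} Join $g_0$ to $g_1$ by any path and take $O=0$. For each small $\tau$, the supremum of $h_0$ on $Z_0\cap\{t=0\}$ is at least $2V$. We have $h_0\leqslant\re F+\tau|\beta|_2^2$, and $|\beta|_2$ is bounded on $Z_0$ uniformly in $\tau$. Use (2.2) with $v=|\psi|$, for which $|dv|\leqslant|\nabla\psi|$, and let $\tau\to0$.\eop

\sect{\S5 The Holonomy of Hyperbolic Cone Structures}

{\sc Theorem 5.1.} {\em Two hyperbolic cone structures on $(X,\Sigma)$ with the same cone angles, all in $(0,2\pi]$, have the same volume and conjugate holonomy representations.}

{\sc Proof.} Call the two cone metrics $\bar g_0,\bar g_1$, and their volumes $V_0,V_1$. By uniqueness of tubular neighborhoods, after an isotopy both metrics have the form
$$dr^2+b^2\sinh^2r\,(d\vartheta+\nu\,dx)^2+\ell^2\cosh^2r\,dx^2,\qquad\vartheta\in\mathbb R/2\pi\mathbb Z,\quad x\in\mathbb R/\mathbb Z,$$
in the same coordinates near each component of $\Sigma$. Here $2\pi b$ is the common cone angle, so $b\leqslant1$. The constants $\nu$ and $\ell$ may differ for the two metrics. Join $\bar g_0$ to $\bar g_1$ by metrics $\bar g_t$ which have this form near $\Sigma$, with constants $\nu_t,\ell_t$, and which are smooth elsewhere.

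{\em Smoothing.} Let $\varepsilon$ be small. If $b<1$, replace $b\sinh r$ in all the $\bar g_t$ by
$$y(r)=\Big(1-\int_0^r\frac{p(s)}{\sinh^2s}\,ds\Big)\sinh r,\qquad p(r)=\varepsilon^4\,\kappa(r/r_1)\,\big(1-\kappa(2r/\varepsilon)\big).$$
Here $\kappa$ is smooth and nondecreasing, equal to 0 on $(-\infty,1]$ and to 1 on $[2,\infty)$. We choose $r_1$ so that the full integral is $1-b$, which makes $r_1$ comparable to $\varepsilon^4$. Then $y=\sinh r$ near $r=0$, and $y=b\sinh r$ for $r\geqslant\varepsilon$. If $b=1$, we take $p=0$.

We obtain smooth metrics $g_t^\varepsilon$, uniformly bi-Lipschitz to a fixed one. In the tubes $r\leqslant\varepsilon$, the three numbers $1+K_l$ do not depend on $t$. They are
$$k_1=\frac{p'}{y\sinh r},\qquad k_2=\frac{p}{y\cosh r},\qquad k_3=0 .$$
They satisfy
$$k_1\geqslant-C\varepsilon,\qquad r^2|k_1|\leqslant C,\qquad0\leqslant k_2\leqslant C .$$
For $t=1$, the form belonging to $k_1$ is $\sigma_1=dr\wedge y(d\vartheta+\nu_1dx)$. Its length in $g_t^\varepsilon$ is $1+O(r^2)$.

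Take $\varepsilon=\tau^2$ and $g_t=(1+8\tau t)g_t^\varepsilon$. For small $\tau$, the sectional curvature of $g_1$ is at least $-1+4\tau$, so \S2 applies. We obtain the $e_t$ from one fixed coframe by the Gram--Schmidt process. From now on, constants do not depend on $\tau$.

With $\sigma_l$ normalized for $g_1^\varepsilon$, in the tubes we have
$$(1+8\tau t)\big(w(g_t)-\tfrac12R_t\big)\leqslant3+\sum_l\big((k_l+8\tau)|\sigma_l|_{g_t^\varepsilon}-k_l\big)\leqslant C .$$
The unbounded term $k_1$ cancels up to $O(r^2k_1)$, and this is where we use that the cone angles agree. So $w(g_t)-\frac12R_t\leqslant C$ on all of $X$, for all $t$. By (2.2), $|u|_3\leqslant C$ on $Z_0$.

For $t=1$ we have $w-\frac12R=3$. For $t=0$ we have $w-\frac12R\leqslant3+C\tau$ outside the tubes, and the tubes have volume $O(\tau^4)$. Also $\vol(g_j)=V_j+O(\tau)$. So on $Z_0\cap\{t=j\}$, for $j=0,1$,
$$h_0\leqslant2V_j+C_2\tau-\tau|\alpha|_2^2-\int\big(2|\nabla\psi|^2+(u-1)^2(u+2)\big)\,dV_j .\eqno(5.1)$$
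Theorem 2.3 with $O=0$ and $\tau\to0$ gives $V_1\leqslant V_0$. By symmetry $V_0=V_1$.

{\em Traces.} On $X-\Sigma$, let $\bar e_j$ and $\bar\omega_j$ be the coframe and the connection of $\bar g_j$. The connection $\bar\cA_j=\bar\omega_j+i\bar e_j$ is flat. The holonomy of $d+\frac12\bar\cA_j$ lies in the group $SL_2(\mathbb C)$ of unit complex quaternions, and it lifts the holonomy of $\bar g_j$. Let $\gamma$ be an embedded loop in $X-\Sigma$, and let $x_j$ be the trace of this holonomy around $\gamma$. By \S1, it is enough to prove that $x_0=x_1$.

Take a compact solid torus $U=S^1\times D^2$ around $\gamma$ in $X-\Sigma$, and a smaller concentric one $U'$. For small $\tau$, the tubes miss $U$. Let $J$ be convolution, in the coordinates of $U$, with a nonnegative smooth kernel of mass 1 and radius $1/\lambda$. Let $O_\lambda(\cA)$ be the mean, over the circles $S^1\times\{\mathrm{pt}\}\subset U'$, of the trace of the holonomy of $d+\frac12J\cA$.

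This function is entire on $L^2$, Lipschitz on bounded sets, and continuous along weakly convergent sequences. The real part of a connection acts unitarily. So parallel transport for $J(A+i\varphi)$ along these circles has norm at most $\exp(C\sup|J\varphi|)$. In particular, for fixed $\lambda$, the function $O_\lambda$ is bounded on $Z_0$ uniformly in $\tau$.

{\sc Lemma 5.2.} {\em Suppose that $A\in L^2(U)$, $|\psi|=1$ and $d\psi+\frac12A\psi-\frac12\psi\bar\omega_j=0$ on $U$. Let $\cA=A+i\psi\bar e_j\bar\psi$. Then
$$|O_\lambda(\cA)-x_j|\leqslant C_3\big(1+|A-\bar\omega_1|_{L^2(U)}^2\big)/\lambda,$$
with $C_3$ independent of $\lambda$.}

{\sc Proof of the lemma.} We have $d\psi+\frac12\cA\psi-\frac12\psi\bar\cA_j=0$ and $|d\psi|_2\leqslant C(1+|A|_2)$. A translation of size $1/\lambda$ changes $\psi$ by at most $C|d\psi|_2/\lambda$ in $L^2$. Hence, on $U'$,
$$|J(\cA\psi)-(J\cA)(J\psi)|_1\leqslant C|\cA|_2|d\psi|_2/\lambda .$$
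So both $J\psi-\psi$ and
$$\mathcal E=d(J\psi)+\tfrac12(J\cA)(J\psi)-\tfrac12(J\psi)\bar\cA_j$$
have norm at most $C(1+|A|_2^2)/\lambda$ in $L^1(U')$.

Let $\Gamma$ and $\Gamma_j$ be the holonomies of $J\cA$ and $\bar\cA_j$ around the circle through a point of $U'$. The imaginary part of $\cA$ is bounded, so all parallel transports are bounded independently of $A$ and $\lambda$. Integrating around the circle gives $|\Gamma\,J\psi-J\psi\,\Gamma_j|\leqslant C\oint|\mathcal E|$. Since $|\psi|=1$, it follows that
$$|\tr\Gamma-x_j|\leqslant C\Big(\oint|\mathcal E|+|J\psi-\psi|\Big).$$
Now average over $U'$.\eop

Fix a large number $B$, and then $\lambda\geqslant BC_3$. For small $\tau$ we may apply Theorem 2.3 to $O=\tau B(O_\lambda-x_1)$. We claim that for small $\tau$, all $|\zeta|=1$ and $j=0,1$,
$$\mu_j(\zeta)\leqslant2V_1+\tau\big(C_2+2+B\re\zeta(x_j-x_1)\big).\eqno(5.2)$$

Otherwise there are sequences $\tau\to0$, $\zeta\to\zeta_\infty$ and $z\in Z_0\cap\{t=j\}$ for which $h_0+\re\zeta O$ exceeds the right side. Since $O/\tau$ is bounded, (5.1) shows that $|\alpha|_2$ is bounded, that $\nabla\psi\to0$ in $L^2$, and that $u\to1$ in $L^2$. On $U$ the spinors are then bounded in $L^6$ and in $W^{1,3/2}$. Pass to a subsequence along which $\psi$ converges in $L^4(U)$ and $A$ converges weakly in $L^2(U)$.

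The limit $(A_\infty,\psi_\infty)$ satisfies the hypotheses of Lemma 5.2, and $O_\lambda$ converges to its value at the limit. Put $n=|A_\infty-\bar\omega_1|_{L^2(U)}^2$, measured with $\bar g_1$. By (5.1), weak lower semicontinuity and Lemma 5.2,
$$\limsup\frac{h_0+\re\zeta O-2V_1}{\tau}\leqslant C_2-n+B\re\zeta_\infty(x_j-x_1)+(1+n).$$
This contradicts the choice of the sequence, and (5.2) is proved.

The mean of $\min(0,\re\zeta(x_0-x_1))$ over the unit circle is $-|x_0-x_1|/\pi$. Also $2V\geqslant2V_1-C\tau$. So Theorem 2.3 and (5.2) give
$$B|x_0-x_1|/\pi\leqslant C+C_2+2 .$$
The right side does not depend on $B$. Hence $x_0=x_1$, and Theorem 5.1 is proved.\eop

\sect{\S6 The Moduli Space and the Volume Inequality}

{\sc Proof of Theorem A.} By Theorem 5.1, the two structures have conjugate holonomy representations. By Theorem 1.2, they define the same marked structure. So the map to the cone angles is injective. By Theorem 1.1, it is a homeomorphism onto an open subset of $(0,2\pi]^m$.\eop

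{\sc Proof of Theorem B.} Apply Corollary 4.1 to the metric $(1+\varepsilon)g_1$. This replaces the weights $1+K_l$ in $w$ by $1+\varepsilon+K_l$. Drop the term $|dv|^2$, use $cv^2-v^6\leqslant2(c_+/3)^{3/2}$ at each point, and let $\varepsilon\to0$.\eop

{\sc Proof of Theorem C.} Apply Corollary 4.1 to the metric $\varepsilon g_1$. The hypothesis on 2-vectors gives $|\sigma_l|_{g_0}\leqslant1$. So for $\varepsilon g_1$ we have $w(g_0)\leqslant\sum(\varepsilon+K_l)=3\varepsilon+\frac12R(g_1)$, and
$$0<\sup_{v\in H^1}\int\big(3\varepsilon v^2-\tfrac12(R(g_0)-R(g_1))v^2-2|dv|^2\big)\,dV_0 .$$
Thus the lowest eigenvalue of $2\Delta_{g_0}+\frac12(R(g_0)-R(g_1))$ is less than $3\varepsilon$, for every $\varepsilon>0$. The potential is nonnegative, so it vanishes identically.\eop

{\sc Remark.} Theorem A does not describe the image of the moduli space in $(0,2\pi]^m$. We have also not treated singular loci with vertices, for which the smoothing in \S5 would have to be replaced.

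\vspace{0.2in}
{\bf References}
\begin{description}
\item[{[{\bf AST}]}] I. Agol, P. Storm and W. Thurston, Lower bounds on volumes of hyperbolic Haken 3-manifolds, {\em J. Amer. Math. Soc.} {\bf 20}(2007), 1053--1077.
\item[{[{\bf CS}]}] M. Culler and P. Shalen, Varieties of group representations and splittings of 3-manifolds, {\em Ann. of Math.} {\bf 117}(1983), 109--146.
\item[{[{\bf FSS}]}] G. Frenck, T. Schick and L. Sch\"onlinner, Scalar curvature rigidity for products of convex hypersurfaces and even dimensional manifolds, arXiv:2607.09472.
\item[{[{\bf G}]}] M. Gromov, Positive curvature, macroscopic dimension, spectral gaps and higher signatures, in: {\em Functional Analysis on the Eve of the 21st Century, II}, Birkh\"auser, 1996.
\item[{[{\bf GS}]}] S. Goette and U. Semmelmann, Scalar curvature estimates for compact symmetric spaces, {\em Differential Geom. Appl.} {\bf 16}(2002), 65--78.
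\item[{[{\bf HK}]}] C. Hodgson and S. Kerckhoff, Rigidity of hyperbolic cone-manifolds and hyperbolic Dehn surgery, {\em J. Differential Geom.} {\bf 48}(1998), 1--59.
\item[{[{\bf I}]}] I. Izmestiev, Examples of infinitesimally flexible 3-dimensional hyperbolic cone-manifolds, {\em J. Math. Soc. Japan} {\bf 63}(2011), 581--598.
\item[{[{\bf K}]}] S. Kojima, Deformations of hyperbolic 3-cone-manifolds, {\em J. Differential Geom.} {\bf 49}(1998), 469--516.
\item[{[{\bf LX}]}] S. Li and X. Xiang, Global dihedral rigidity of compact convex polyhedra in hyperbolic three-space, arXiv:2612.26694.
\item[{[{\bf Li}]}] M. Listing, Scalar curvature on compact symmetric spaces, arXiv:1007.1832.
\item[{[{\bf Ll}]}] M. Llarull, Sharp estimates and the Dirac operator, {\em Math. Ann.} {\bf 310}(1998), 55--71.
\item[{[{\bf N}]}] J. Nester, A gauge condition for orthonormal three-frames, {\em J. Math. Phys.} {\bf 30}(1989), 624--626.
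\item[{[{\bf We1}]}] H. Weiss, Local rigidity of 3-dimensional cone-manifolds, arXiv:math/0504114.
\item[{[{\bf We2}]}] H. Weiss, Global rigidity of 3-dimensional cone-manifolds, arXiv:math/0504117.
\item[{[{\bf Wi1}]}] E. Witten, A new proof of the positive energy theorem, {\em Comm. Math. Phys.} {\bf 80}(1981), 381--402.
\item[{[{\bf Wi2}]}] E. Witten, Analytic continuation of Chern--Simons theory, arXiv:1001.2933.
\item[{[{\bf Y1}]}] K. Yoshida, Degeneration of 3-dimensional hyperbolic cone structures with decreasing cone angles, arXiv:1909.06622.
\item[{[{\bf Y2}]}] K. Yoshida, Holed cone structures on 3-manifolds, arXiv:2210.14765.
\item[{[{\bf Z}]}] Q. Zhou, The moduli space of hyperbolic cone structures, arXiv:math/9805129.
\end{description}
\end{document}
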